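\documentclass[12pt]{amsart}
\usepackage{times,amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\HD}{\operatorname{HD}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\pitchfork}

\begin{document}
\title[Dimensions of non-uniformly hyperbolic horseshoes]{Non-uniformly hyperbolic horseshoes and their stable sets have the expected dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff dimensions of the non-uniformly hyperbolic horseshoes of Palis and Yoccoz, and of their stable and unstable sets, in the whole range where these horseshoes were constructed. The dimensions are $d_s+d_u$, $1+d_s$ and $1+d_u$, where $d_s$ and $d_u$ are the transverse dimensions of the laminations by stable and unstable curves. This proves a conjecture of Palis and Yoccoz, previously known in a small part of that range, and a conjecture of Matheus, Palis and Yoccoz.
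\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Palis and Yoccoz \cite{PY09} studied the unfolding of a first heteroclinic tangency of a horseshoe whose dimension is a little larger than one. They showed that, for most parameters, the maximal invariant set is a \emph{non-uniformly hyperbolic horseshoe}. The size of its stable set was later investigated by Matheus--Palis \cite{MP} and by Matheus--Palis--Yoccoz \cite{MPY}.

We determine here the Hausdorff dimension of the stable set, of the unstable set, and of the horseshoe itself. We begin with the setting.

\subsection{The Palis--Yoccoz regime}
Let $g_0$ be a $C^\infty$ diffeomorphism of a compact surface, with a horseshoe $K$. Let $p_s,p_u\in K$ be periodic points on different orbits such that $W^s(p_s)$ and $W^u(p_u)$ have a quadratic tangency at a point $q\notin K$. We assume that the union of $K$ and the orbit of $q$ is the maximal invariant set in a neighbourhood $U\cup V$ of this union. Let $(g_t)$ be a smooth family which unfolds the tangency with non-zero speed, the new intersections appearing for $t>0$. Put
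\[
\Lambda_{g_t}=\bigcap_{n\in\mathbb Z}g_t^{-n}(U\cup V).
\]
Write $d_s^0$ and $d_u^0$ for the transverse dimensions of $W^s(K)$ and $W^u(K)$, and let $d^0=d_s^0+d_u^0=\HD(K)$. The regime of \cite{PY09} is
\begin{equation}\label{e.PY}
d^0>1,\qquad (d^0)^2+(\max\{d_s^0,d_u^0\})^2<d^0+\max\{d_s^0,d_u^0\}.
\end{equation}

Under \eqref{e.PY}, Palis and Yoccoz construct a set of \emph{strongly regular parameters} of Lebesgue density one at $t=0^+$. For these parameters $W^s(\Lambda_{g_t})$ and $W^u(\Lambda_{g_t})$ have zero area. They contain laminations by \emph{stable curves} and \emph{unstable curves}, whose transverse dimensions $d_s$ and $d_u$ are close to $d_s^0$ and $d_u^0$. It is suggested in \cite[p.~14]{PY09} that $\HD(W^s(\Lambda_{g_t}))$ should be close to $1+d_s$, and perhaps equal to it. To our knowledge, the best results so far are the following.

\begin{theorem}[\cite{MP} and {\cite[Theorem 1.4]{MPY}}]\label{t.old}
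Assume \eqref{e.PY} and let $t$ be strongly regular. Then $\HD(W^s(\Lambda_{g_t}))<2$. The equality $\HD(W^s(\Lambda_{g_t}))=1+d_s$ holds if, in addition, the number
\[
\beta^*=\frac{(1-\min\{d_s^0,d_u^0\})\,d^0}{\max\{d_s^0,d_u^0\}\,(\max\{d_s^0,d_u^0\}+d^0-1)}
\]
exceeds $5/3$ and satisfies an upper bound in terms of the eigenvalues of $p_s$ and $p_u$.
\end{theorem}

The condition $\beta^*>5/3$ selects about $3\%$ of the region \eqref{e.PY}. The formula $\HD(\Lambda_{g_t})=d_s+d_u$ is conjectured in \cite[Remark 1.8]{MPY}, where Theorem \ref{t.old} is seen to give only the upper bound $1+\min\{d_s,d_u\}$.

\subsection{Statement of the main theorems}
Both conjectures hold with no hypothesis beyond \eqref{e.PY}.

\begin{theorem}\label{t.A}
Assume \eqref{e.PY}. For every strongly regular parameter $t$,
\[
\HD(W^s(\Lambda_{g_t}))=1+d_s\qquad\text{and}\qquad \HD(W^u(\Lambda_{g_t}))=1+d_u .
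\]
\end{theorem}

\begin{theorem}\label{t.B}
Assume \eqref{e.PY}. For every strongly regular parameter $t$,
\[
\HD(\Lambda_{g_t})=d_s+d_u .
\]
\end{theorem}

\begin{remark}
The definition of strongly regular parameters involves constants $0<\eps_0\ll\eta\ll\tau\ll1$. As in \cite{PY09,MP,MPY}, these are taken small enough in terms of the family. We exclude no further parameters.
\end{remark}

\begin{remark}
For conservative diffeomorphisms $d_s^0=d_u^0$. The equality in Theorem \ref{t.old} then requires $\HD(K)<22/21$, whereas Theorems \ref{t.A} and \ref{t.B} apply for $1<\HD(K)<6/5$. We make no claim outside \eqref{e.PY}.
\end{remark}

Apart from the results of \cite{PY09}, we use \eqref{e.PY} only through $d^0>1$ and
\begin{equation}\label{e.room}
2(d^0-1)<\min\{d_s^0,d_u^0\}.
\end{equation}
To check \eqref{e.room}, let $m=\max\{d_s^0,d_u^0\}$. Then $\frac12(d^0+m)^2\le (d^0)^2+m^2<d^0+m$. Hence $d^0+m<2$, which is \eqref{e.room}.

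\subsection{Outline of the proofs}
The points of the stable set whose forward orbits miss the stable curves form an \emph{exceptional set} $\cE^+$. It is covered by pull-backs of very thin strips under long compositions of affine-like maps and folds.

We keep from \cite{MPY} the idea of estimating the Hausdorff measure of a planar set by its area and the length of its boundary. In \cite{MPY} this length is bounded by the supremum of a derivative, which is very large. We show that the boundary is in fact short: its length is at most an arbitrarily small negative power of the widths involved. The proof combines estimates on the higher derivatives of affine-like iterates with the one-dimensional case of Yomdin's reparametrization argument \cite{Yo}. It gives $\HD(\cE^+)\le 1+2(d^0-1)+o(1)$, and Theorem \ref{t.A} follows from \eqref{e.room}.

For Theorem \ref{t.B}, we first prove that the two laminations have transverse \emph{box} dimensions $d_s$ and $d_u$. This handles the points of $\Lambda_{g_t}$ that are exceptional in neither time direction. An exceptional point of $\Lambda_{g_t}$ also has a past. Using it, we place the point in the middle of a long affine-like iterate. The point depends in a uniformly Lipschitz way on the two boundary coordinates of that iterate, so we can build the covering in those coordinates. In this way we never estimate the angle between stable and unstable directions, which is the difficulty pointed out in \cite{MPY}.

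\subsection{Organization of the paper}
Section \ref{s.prelim} lists what we use from \cite{PY09}. Theorem \ref{t.A} is proved in Section \ref{s.stable}. Section \ref{s.cover} contains the covering estimates for the laminations, and Theorem \ref{t.B} is proved in Section \ref{s.horseshoe}.

\section{Preliminaries}\label{s.prelim}

Except for Lemma \ref{l.basic}, this section recalls material from \cite{PY09}; see also the summaries in \cite[Section 2]{MP} and \cite[Section 2]{MPY}. The theory is symmetric under time reversal, which exchanges vertical and horizontal strips. We use the symmetric version of each statement without further comment.

\subsection{Parameters and constants}
Fix a strongly regular parameter $t$, and write $g=g_t$ and $\Lambda=\Lambda_{g_t}$. Thus $\{t\}=\bigcap I_m$, where
\[
I_0=[\eps_0,2\eps_0]\supset I_1\supset\cdots,\qquad |I_{m+1}|=|I_m|^{1+\tau}.
\]
The letter $I$ will denote one of these intervals. They are $\beta$-regular (see \S\ref{ss.trans}) for a fixed $\beta>1$. We fix $\beta_1\in(1,\beta)$ and take $\tau,\eta$ so small that $\beta_1<\beta(1-\eta)/(1+\tau)$.

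Positive constants $C,c$ may depend on the family, on $\beta,\beta_1$, and on auxiliary numbers $\kappa,r,\eps$ chosen before $\tau$. They do not depend on $\tau,\eta,\eps_0$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ for $a\lesssim b\lesssim a$.

\subsection{Affine-like iterates}
The horseshoe has a Markov partition by disjoint rectangles $R_a$, with coordinates $(x,y)$ and union $R$. A parabolic tongue $L_u\subset R$ leaves $R$ and returns after $N_0$ iterates as a tongue $L_s$. The \emph{folding map} is $G=g^{N_0}:L_u\to L_s$. The set $\Lambda$ is the maximal invariant set in $\widehat R=R\cup\bigcup_{0<i<N_0}g^i(L_u)$. Let $W^s_{\rm loc}$ be the set of points of $R$ whose forward orbit stays in $\widehat R$, and define $W^u_{\rm loc}$ symmetrically.

Section 5 of \cite{PY09} defines increasing classes $\cR(I_m)$ of affine-like iterates. Let $\cR$ be their union. An element $F=(P,Q,n)$ of $\cR$ is the restriction of $g^n$ to a vertical strip $P$. Its image is a horizontal strip $Q$, and the intermediate images lie in $\widehat R$. The identity maps of the rectangles are included. The word \emph{strip} will always refer to an element of $\cR$.

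Each $F$ has a smooth implicit representation $(A,B)$, defined on a product of intervals by
\[
F(A(y,x),y)=(x,B(y,x)).
\]
The graphs of the functions $A(\cdot,x)$ and $B(y,\cdot)$ are the \emph{leaves} of $P$ and $Q$. The \emph{widths} are $|P|=\max|A_x|$ and $|Q|=\max|B_y|$. The cone and distortion conditions give
\begin{equation}\label{e.cone}
\begin{gathered}
|A_x|\asymp|P|\le1,\qquad |B_y|\asymp|Q|\le1,\\
|A_y|\le u_0^{-1},\qquad |B_x|\le v_0^{-1},\qquad u_0v_0>1 .
\end{gathered}
\end{equation}
In particular, the Jacobian of $F^{-1}$ is $\asymp|P|/|Q|$. We use the following properties \cite[Sections 3, 5 and 6]{PY09}.

\begin{itemize}
\item[(A1)] If $F_0\in\cR$ ends in the rectangle where $F_1\in\cR$ starts, their \emph{simple composition} $F_1\circ F_0$ is in $\cR$. Its widths are $\asymp|P_0||P_1|$ and $\asymp|Q_0||Q_1|$. The class $\cR(I_0)$ consists of the simple compositions of transitions of the Markov partition. We call its elements \emph{pure}; their widths are $\lesssim\lambda^{-n}$ for some $\lambda>1$.
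\item[(A2)] Every element with $n>1$ is a simple composition, or an allowed parabolic composition (see below), of two shorter elements.
\item[(A3)] Two vertical strips are disjoint or nested, and the thinner one has the larger $n$. A \emph{child} of $P$ is a maximal strip strictly contained in $P$, and $P$ is its \emph{parent}. A child comes either from a simple composition of $(P,Q,n)$ with one transition (a \emph{simple} child), or from an allowed parabolic composition of $(P,Q,n)$ with another element.
\end{itemize}

\subsection{The folding map}\label{ss.fold}
Let $P_s$ and $Q_u$ be the thinnest pure strips containing $L_s$ and $L_u$ respectively. Their widths are $\asymp\eps_0$. By \cite[\S2.3]{PY09}, the relation $G(x_u,y_u)=(x_s,y_s)$ can be written, with an auxiliary coordinate $w$, as
\[
x_u=X_u(w,y_u),\qquad y_s=Y_s(w,x_s),\qquad w^2=\theta(y_u,x_s).
\]
The functions $X_u,Y_s,\theta$ are smooth on fixed neighbourhoods. The derivatives $\partial_wX_u$, $\partial_wY_s$, $\theta_y$, $\theta_x$ are bounded away from zero.

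Call a graph $y=\psi(x)$ in $Q_u$, or $x=\varphi(y)$ in $P_s$, \emph{flat} if its derivative is $O(\eps_0)$ and is $O(\eps_0)$-Lipschitz. The leaves of strips contained in $Q_u$ or $P_s$ are flat, by condition (R4) of \cite{PY09}. Parametrize two flat graphs by $w$, as $y_u=\widetilde\psi(w)$ and $x_s=\widetilde\varphi(w)$, and set
\[
f_{\psi,\varphi}(w)=w^2-\theta(\widetilde\psi(w),\widetilde\varphi(w)),\qquad \delta(\psi,\varphi)=-\min f_{\psi,\varphi}.
\]
The zeros of $f_{\psi,\varphi}$ correspond to the points of the first graph which $G$ sends to the second. We have $1\le f''_{\psi,\varphi}\le3$ almost everywhere. The function $f_{\psi,\varphi}$ is monotone in $\psi$ and in $\varphi$. Displacing one graph by an amount of order $\sigma$ changes it by an amount of order $\sigma$.

For $Q\subset Q_u$ and $P\subset P_s$, let $\delta(Q,P)$ be the minimum of $\delta(\psi,\varphi)$ over their leaves. Then $\delta(Q,P)\lesssim\eps_0$, and for $Q'\subset Q$ and $P'\subset P$,
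\begin{equation}\label{e.delta}
\delta(Q,P)\le\delta(Q',P')\le\delta(Q,P)+C(|P|+|Q|).
\end{equation}
If $\delta=\delta(Q_0,P_1)$ is much larger than $|Q_0|+|P_1|$, then $F_1\circ G\circ F_0$ has two affine-like branches, called its \emph{parabolic compositions}. By \cite[\S3.5]{PY09}, their widths satisfy
\begin{equation}\label{e.widths}
|P|\asymp|P_0||P_1|\delta^{-1/2},\qquad |Q|\asymp|Q_0||Q_1|\delta^{-1/2}.
\end{equation}

\subsection{Transversality and regularity}\label{ss.trans}
The parabolic compositions of $F_0,F_1\in\cR(I)$ are \emph{allowed}, and belong to $\cR(I)$, when a transversality relation $Q_0\tr_IP_1$ holds. This relation concerns strips contained in $Q_u$ and $P_s$. It persists when $I$ decreases, and it never holds for $I=I_0$. We write $Q\tr P$ if $Q\tr_IP$ for some $I$. We need three of its properties \cite[\S5.4 and Section 6]{PY09}.

\begin{itemize}
\item[(B1)] \emph{Heredity.} If $Q\tr P$, $Q'\subset Q$ and $P'\subset P$, then $Q'\tr P'$.
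\item[(B2)] \emph{Concavity.} If $Q'\subset Q$, $P'\subset P$, $Q'\tr P$ and $Q\tr P'$, then $Q\tr P$.
\item[(B3)] If $Q\tr_IP$, then $\delta(Q,P)\gtrsim|I|+|P|^{1-\eta}+|Q|^{1-\eta}$. Conversely, if $\delta(Q,P)\ge C\max\{|P|,|Q|\}^{1-\eta}$ with $C$ large, then $Q\tr P$.
\end{itemize}
By \eqref{e.delta} and (B3),
\begin{equation}\label{e.delta2}
\delta(Q',P')\asymp\delta(Q,P)\quad\text{whenever }Q\tr P,\ Q'\subset Q,\ P'\subset P.
\end{equation}

Each strip of $\cR(I)$ is either \emph{$I$-transverse} or \emph{$I$-critical} \cite[\S5.6]{PY09}. An $I$-transverse strip stays transverse when $I$ decreases. We use these notions only through the following facts.

\begin{itemize}
\item[(B4)] If $P$ is $I$-transverse, every $z\in\Lambda\cap L_u$ with $G(z)\in P$ lies in a strip $Q'$ such that $Q'\tr_IP$.
\item[(B5)] \emph{Regularity.} If $(P,Q,n)\in\cR(I)$ and both $P$ and $Q$ are $I$-critical, then $|P|,|Q|<|I|^\beta$.
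\item[(B6)] If $(P,Q,n)\in\cR(I_{m+1})\setminus\cR(I_m)$, there is $(P^*,Q^*,n^*)\in\cR(I_m)$ such that $P\subset P^*$ and $Q^*$ is $I_m$-critical. This is part of the structure theorem \cite[Theorem 2]{PY09}.
\end{itemize}

\begin{lemma}\label{l.basic}
\begin{itemize}
\item[(a)] An element of $\cR$ which is not pure is an allowed parabolic composition of two shorter elements.
\item[(b)] If $P^0\supsetneq P^1\supsetneq\dots\supsetneq P^l$ are strips, then $|P^l|\lesssim\lambda^{-l}|P^0|$.
\item[(c)] Every strip meets $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We use induction and (A2). Suppose that $F=F''\circ F'$ is a simple composition in which $F'$ is a branch of $F_1\circ G\circ F_0$. Then $F$ is a branch of $(F''\circ F_1)\circ G\circ F_0$, which is allowed by (B1). The case where $F''$ is not pure is symmetric.

(b) A run of $j$ simple children multiplies the width by at most $C\lambda^{-j}$. By \eqref{e.widths} and (B3), passing to a non-simple child multiplies it by at most $C\delta^{1/2}\lesssim\eps_0^{1/2}$. This small factor absorbs the constants.

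(c) Take a local unstable manifold of the horseshoe crossing $P$, and a local stable manifold crossing $Q$. By \eqref{e.cone}, some point of the first is sent by $F$ to the second. That point is in $\Lambda$.
\end{proof}

\subsection{Stable curves and the exceptional set}\label{ss.exc}
A \emph{stable curve} is the intersection of an infinite strictly decreasing sequence of vertical strips. Let $\Gamma^s$ be the union of the stable curves (it is $\widetilde{\cR}^\infty_+$ in \cite{PY09}), and let $\Gamma^u$ be the union of the unstable curves. The set $\Gamma^s$ is a lamination by $C^{1+\rm Lip}$ graphs with Lipschitz holonomy. In each rectangle its transverse Hausdorff dimension is $d_s$, and $d_s$ is as close to $d_s^0$ as we wish \cite[\S10.5 and Theorem 4]{PY09}. Stable curves in $P_s$ are flat, being limits of flat leaves.

The \emph{exceptional set} is
\[
\cE^+=\{z\in W^s_{\rm loc}: g^n(z)\notin\Gamma^s\text{ for all }n\ge0\},
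\]
and $\cE^-$ is defined symmetrically. Since $W^s(\Lambda)$ is the union of the backward iterates of $\Gamma^s\cup\cE^+$,
\begin{equation}\label{e.max}
\HD(W^s(\Lambda))=\max\{1+d_s,\HD(\cE^+)\}.
\end{equation}

The \emph{parabolic core} $c(P)$ is the set of points of $P\cap W^s_{\rm loc}$ lying in no child of $P$. Its image under $F$ is contained in $L_u$. Let $\cC_-$ be the set of elements with $c(P)\neq\emptyset$. Define $c(Q)\subset W^u_{\rm loc}$ and $\cC_+$ symmetrically.

For $z\in W^s_{\rm loc}$, write $z_i=g^i(z)$ and define the \emph{itinerary} of $z$ as follows. Put $i_0=0$. If $z_{i_j}\in\Gamma^s$, stop. Otherwise, let $F_j=(P_j,Q_j,n_j)$ be the element with $z_{i_j}\in c(P_j)$, and put
\[
e_j=i_j+n_j,\qquad i_{j+1}=e_j+N_0 .
\]
Points of $\cE^+$ have infinite itineraries. Let $\cE^+(P_0,\dots,P_k)$ be the set of those whose itinerary starts with $P_0,\dots,P_k$. The sequence $(P_0,\dots,P_k)$ is \emph{admissible} if this set is non-empty.

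The following four estimates come from \cite[Section 11]{PY09}. They are also the input of \cite[Section 3]{MPY}.

\begin{itemize}
\item[(C1)] For $F\in\cC_-$ we have $\diam F(c(P))\lesssim|Q|^{(1-\eta)/2}$ (Proposition 62).
\item[(C2)] An admissible sequence satisfies $\max\{|P_1|,|Q_1|\}\le\eps_0^{\beta}$ and
\[
\max\{|P_{j+1}|,|Q_{j+1}|\}\le|Q_j|^{\beta_1}\quad\text{for }j\ge1
\]
(Lemma 24; we absorbed the constant by lowering the exponent to $\beta_1$).
\item[(C3)] The number of admissible sequences $(P_0,\dots,P_k)$ with given $P_0$ and $Q_k$ is $\lesssim|Q_k|^{-C\eta}$ (p.~193).
\item[(C4)] Given $\kappa>0$, if $\tau$ is small enough then $\sum_{\cC_-}|Q|^{d^0-1+\kappa}<\infty$ (pp.~186--188).
\end{itemize}
By (C2), $|Q_k|\le\eps_0^{\beta_1^k}$ for $k\ge1$. In particular, $C^k\le|Q_k|^{-\eta}$ for any given constant $C$, once $\eps_0$ is small.

Finally, for an element $F$ and an interval $J$, we define the vertical and horizontal \emph{bands}
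\[
P[J]=\{(A(y,x),y):x\in J\},\qquad Q[J]=\{(x,B(y,x)):y\in J\}.
\]
Their \emph{widths} are $|P||J|$ and $|Q||J|$. By (C1), $c(P)$ lies in a band $P[J]$ with $|J|\lesssim|Q|^{(1-\eta)/2}$.

\section{The dimension of the stable set}\label{s.stable}

By \eqref{e.room}, \eqref{e.max} and time reversal, Theorem \ref{t.A} follows from the next statement.

\begin{theorem}\label{t.exc}
Let $\kappa>0$. If $\tau,\eta,\eps_0$ are small enough, then
\[
\HD(\cE^+)\le1+2(d^0-1)+\kappa .
\]
\end{theorem}

Throughout this section $r\ge2$ is a fixed integer. It will be chosen in \S\ref{ss.proofA}, in terms of $\kappa$ and $\beta_1$.

\subsection{Higher derivatives of affine-like iterates}
For $T\ge1$ and a smooth map $h$, put
\[
\|h\|_T=\max_{|\alpha|\le r}T^{-|\alpha|}\sup|\partial^\alpha h|.
\]
The following rules hold with constants independent of $T$. Indeed, dilating all coordinates by $T$ reduces them to the standard case $T=1$.
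\begin{itemize}
\item $\|h_1h_2\|_T\lesssim\|h_1\|_T\|h_2\|_T$. If $\|h\|_T\lesssim1\lesssim|h|$, then $\|1/h\|_T\lesssim1$.
\item If $\|D\Phi\|_T\lesssim1$, then $\|h\circ\Phi\|_T\lesssim\|h\|_T$.
\item If $H(V(p),p)=0$, and $\|DH\|_T\lesssim1\lesssim|\det\partial_vH|$ near the graph of $V$, then $\|DV\|_T\lesssim1$.
\end{itemize}

Let $C_0$ be a bound, given by \eqref{e.cone}, for the first derivatives of all implicit representations. For $F\in\cR$, let $T(F)$ be the least $T\ge1$ such that
\begin{equation}\label{e.T}
\|DA\|_T,\ \|DB\|_T\le C_0,\qquad\|A_x\|_T\le|P|,\qquad\|B_y\|_T\le|Q| .
\end{equation}
The terms with $\alpha=0$ satisfy these bounds automatically. Hence, if \eqref{e.T} holds up to a multiplicative constant, then $T(F)\lesssim T$.

\begin{lemma}\label{l.comp}
If $F$ is a simple or an allowed parabolic composition of $F_0$ and $F_1$, then $T(F)\lesssim\max\{T(F_0),T(F_1)\}$.
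\end{lemma}

\begin{proof}
Let $T$ be this maximum. By symmetry it is enough to treat $A$.

For a simple composition, the intermediate point $(X,Y)$ solves $X=A_1(Y,x)$, $Y=B_0(y,X)$. The determinant of this system is
\[
\Delta=1-A_{1,y}B_{0,x}\ge1-(u_0v_0)^{-1},
\]
so $\|D(X,Y)\|_T\lesssim1$. Now $A=A_0(y,X)$ and $A_x=A_{0,x}A_{1,x}/\Delta$. Therefore $\|DA\|_T\lesssim1$ and $\|A_x\|_T\lesssim|P_0||P_1|\asymp|P|$.

For a parabolic composition, put $\delta=\delta(Q_0,P_1)$. Solve
\[
x_u=X_u(w,y_u),\qquad y_u=B_0(y,x_u)
\]
for $x_u$ and $y_u$ as functions of $(w,y)$. The determinant is $\Delta_0=1+O(\eps_0)$, and $\partial_yy_u=B_{0,y}/\Delta_0$. So $\|D(x_u,y_u)\|_T\lesssim1$ and $\|\partial_y(x_u,y_u)\|_T\lesssim|Q_0|$. In the same way we obtain $x_s$ and $y_s$ as functions of $(w,x)$. The function $f(w,y,x)=w^2-\theta(y_u,x_s)$ then satisfies
\[
\|Df\|_T\lesssim1,\qquad\|f_y\|_T\lesssim|Q_0|,\qquad\|f_x\|_T\lesssim|P_1|.
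\]
The branch $F$ corresponds to a solution $w=W(y,x)$ of $f=0$. Along it $|f_w|\asymp\delta^{1/2}$, because $f_{ww}\asymp1$ and $-\min_wf\asymp\delta$.

Set $H(v,y,x)=\delta^{-1}f(\delta^{1/2}v,y,x)$. By (B3),
\[
\|H_y\|_T\lesssim|Q_0|/\delta\le1,\qquad\|H_x\|_T\lesssim|P_1|/\delta\le1 .
\]
Near the graph of $V=\delta^{-1/2}W$ we have $|H_v|\asymp1$. For $j\ge2$ we have $\partial_v^jH=\delta^{j/2-1}\partial_w^jf=O(T^{j-1})$. The other derivatives of $H_v$ are derivatives of $H_y$ or $H_x$. Thus $\|DH\|_T\lesssim1$ near this graph, and so $\|DV\|_T\lesssim1$. The identities $V_x=-H_x/H_v$ and $V_y=-H_y/H_v$ now give
\begin{equation}\label{e.W}
\|W_x\|_T\lesssim|P_1|\delta^{-1/2},\qquad\|W_y\|_T\lesssim|Q_0|\delta^{-1/2}.
\end{equation}
Finally, $A=A_0(y,x_u(W,y))$ and $A_x=A_{0,x}\,\partial_wx_u\,W_x$. Hence $\|DA\|_T\lesssim1$ and, by \eqref{e.widths},
\[
\|A_x\|_T\lesssim|P_0||P_1|\delta^{-1/2}\asymp|P| .\qedhere
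\]
\end{proof}

\begin{proposition}\label{p.tame}
Let $\eps>0$. If $\eps_0$ is small enough, then $T(F)\le C(|P||Q|)^{-\eps}$ for all $F\in\cR$.
\end{proposition}

\begin{proof}
Write $\pi(F)=|P||Q|$. Cutting a pure element repeatedly in the middle, Lemma \ref{l.comp} gives $T(F)\lesssim(n+1)^C$. Since $\pi(F)\lesssim\lambda^{-n}$, there is a constant $C_1$ such that $T(F)\le C_1\pi(F)^{-\eps}$ for all pure $F$.

We extend this bound to $\cR$, with the same $C_1$, by induction on $n$. By Lemma \ref{l.basic}(a), a non-pure $F$ is a parabolic composition of shorter elements $F_0,F_1$. By \eqref{e.widths} and (B3),
\[
\pi(F)\asymp\pi(F_0)\pi(F_1)\delta^{-1}\lesssim\pi(F_0)|P_1|^\eta\lesssim\eps_0^\eta\,\pi(F_0).
\]
Likewise $\pi(F)\lesssim\eps_0^\eta\pi(F_1)$. Lemma \ref{l.comp} then yields $T(F)\le C\eps_0^{\eta\eps}\,C_1\pi(F)^{-\eps}$. For small $\eps_0$ we have $C\eps_0^{\eta\eps}\le1$.
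\end{proof}

\subsection{Pull-backs of smooth arcs}
An \emph{arc} is the image of a $C^r$ map $\gamma:[0,1]\to\mathbb R^2$ with $\|\gamma^{(j)}\|\le1$ for $1\le j\le r$. A curve whose derivatives up to order $r$ are bounded by $N\ge1$ is a union of at most $2N$ arcs. The next lemma is the one-variable case of an argument of Yomdin \cite{Yo}.

\begin{lemma}\label{l.yomdin}
Let $h:[0,1]\to\mathbb R$ satisfy $|h^{(r)}|\le N$, where $N\ge1$. Then $h^{-1}([0,1])$ is covered by $\lesssim N^{1/r}$ intervals on each of which, after affine reparametrization by $[0,1]$, the $C^r$ norm of $h$ is $\lesssim1$.
\end{lemma}

\begin{proof}
After cutting $[0,1]$ into $\lceil N^{1/r}\rceil$ equal parts and reparametrizing, we may assume $N=1$. Then $h$ is at $C^r$ distance at most $1$ from its Taylor polynomial $p$ of degree $r-1$. The set $\{|p|\le2\}$ contains $h^{-1}([0,1])$ and is a union of at most $r$ intervals. Reparametrized on one of them, $p$ is a polynomial of degree less than $r$ bounded by $2$ on $[0,1]$. Its derivatives are therefore bounded in terms of $r$.
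\end{proof}

\begin{lemma}\label{l.pull}
If $\eps_0$ is small enough, the following holds for every $F\in\cR$. The boundary of any band $P[J]$, and the set $F^{-1}(\gamma\cap Q)$ for any arc $\gamma$, are each covered by $\lesssim(|P||Q|^2)^{-1/r}$ arcs.
\end{lemma}

\begin{proof}
Let $T=T(F)$. By Proposition \ref{p.tame} with $\eps$ small, it suffices to find covers by $\lesssim T^C|Q|^{-1/r}$ arcs. For the boundary of a band this is immediate from \eqref{e.T}.

Let $[y^-,y^+]$ be the range of the variable $y$ of $B$, and put
\[
B^-(x)=B(y^-,x),\qquad \Delta(x)=\int_{y^-}^{y^+}B_y(y,x)\,dy .
\]
Then $|\Delta|\asymp|Q|$ and $\|\Delta\|_T\lesssim|Q|$. The function $h(x,y')=(y'-B^-(x))/\Delta(x)$ takes values in $[0,1]$ on $Q$, and
\[
h(x,B(y,x))=\Delta(x)^{-1}\int_{y^-}^yB_y(\xi,x)\,d\xi .
\]
The right side has $C^r$ norm $\lesssim T^C$, and its derivative in $y$ is $\asymp1$. Solving for $y$, we can write $F^{-1}=\Psi\circ(x,h)$ on $Q$. Here $\Psi$ is defined on a rectangle and has $C^r$ norm $\lesssim T^C$.

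Extend $\Psi$ to the plane, and extend $B^-$ and $|Q|/\Delta$ to the line, with comparable $C^r$ norms. If $\gamma$ meets $Q$, then $h\circ\gamma$ is defined on $[0,1]$ and its $r$-th derivative is $\lesssim T^C/|Q|$. Apply Lemma \ref{l.yomdin} to it. On each of the resulting $\lesssim T^C|Q|^{-1/r}$ intervals, the reparametrized curve $(x,h)\circ\gamma$ has bounded $C^r$ norm. Its image under $\Psi$ is thus a union of $\lesssim T^C$ arcs. These arcs cover $F^{-1}(\gamma\cap Q)$.
\end{proof}

We also need an elementary substitute for \cite[Lemma 3.2]{MPY}.

\begin{lemma}\label{l.area}
Let $X$ be a compact planar set of area at most $\rho\le1$ whose boundary is covered by $N\ge1$ arcs. Then $X$ is covered by $\lesssim N/\rho$ squares of side $\rho$.
\end{lemma}

\begin{proof}
In a grid of mesh $\rho$, at most $CN/\rho$ squares meet $\partial X$. Any other square meeting $X$ is contained in $X$, and there are at most $1/\rho$ of those.
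\end{proof}

\subsection{Proof of Theorem \ref{t.exc}}\label{ss.proofA}
Put $s=2(d^0-1)+\kappa$ and $\chi=1-1/\beta_1$. Choose $r$ so large that
\begin{equation}\label{e.r}
\frac1r\le s\chi\qquad\text{and}\qquad\frac2{r\chi}\le\frac\kappa8 .
\end{equation}
As $\cR$ is countable, it suffices to prove that $\HD(\cE^+(P_0,P_1))\le1+s$ for fixed $P_0,P_1$. We denote by $C_*$ constants which may depend on these two strips.

Let $(P_0,\dots,P_k)$ be admissible, with $k\ge2$. Let $X_k=P_k[J]$ be a band containing $c(P_k)$, with $|J|\lesssim|Q_k|^{(1-\eta)/2}$. For $j<k$, define
\[
X_j=F_j^{-1}\big(Q_j\cap L_u\cap G^{-1}(X_{j+1})\big).
\]
The compact set $X_0$ contains $\cE^+(P_0,\dots,P_k)$.

\emph{Area.} The Jacobian of $F_j^{-1}$ is $\lesssim|P_j|/|Q_j|$, and that of $G^{-1}$ is bounded. By (C2), $|P_j|/|Q_{j-1}|\le|P_j|^\chi$ for $j\ge2$. Hence
\begin{align*}
\operatorname{area}(X_0)&\le C^k\,|P_k||Q_k|^{(1-\eta)/2}\prod_{j<k}\frac{|P_j|}{|Q_j|}\\
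&\le C_*C^k\,|Q_k|^{(1-\eta)/2}\prod_{j=2}^k|P_j|^\chi=:\rho .
\end{align*}
Note that $\rho\to0$ as $k\to\infty$, uniformly in the sequence.

\emph{Boundary.} We have
\[
\partial X_j\subset\partial P_j\cup F_j^{-1}\Big(Q_j\cap\big(\partial L_u\cup G^{-1}(\partial X_{j+1}\cap L_s)\big)\Big).
\]
The set $\partial L_u$ is covered by a bounded number of arcs. The same is true of $G^{-1}(\gamma\cap L_s)$ for any arc $\gamma$, because $G^{-1}$ extends to a smooth map with bounded $C^r$ norm. By Lemma \ref{l.pull} and descending induction on $j$, the set $\partial X_0$ is covered by $N$ arcs, where
\[
N\le C^k\prod_{j=0}^k(|P_j||Q_j|^2)^{-1/r}\le C_*C^k\,|Q_k|^{-2/(r\chi)}\prod_{j=2}^k|P_j|^{-1/r}.
\]
In the last step we used $\prod_{j=1}^k|Q_j|\ge|Q_k|^{1/\chi}$, which follows from (C2).

\emph{Summation.} For large $k$, Lemma \ref{l.area} covers $X_0$ by $\lesssim N/\rho$ squares of side $\rho$. By \eqref{e.r}, the sum of the $(1+s)$-th powers of their diameters is at most
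\[
CN\rho^s\le C_*\,|Q_k|^{s(1-\eta)/2-\kappa/8-\eta}.
\]
Add these bounds over the admissible sequences, using (C3). For small $\eta$ we obtain a cover of $\cE^+(P_0,P_1)$ such that
\[
\sum\diam^{1+s}\le C_*\sum_{\cC_-,\ |Q|\le\eps_0^{\beta_1^k}}|Q|^{d^0-1+\kappa/4}.
\]
By (C4), the right side tends to $0$ as $k\to\infty$. This proves Theorem \ref{t.exc}, and with it Theorem \ref{t.A}. \qed

\section{Coverings by bands}\label{s.cover}

The goal of this section is to cover a strip efficiently at any prescribed scale. The obstacle is that a child can be much thinner than its parent.

\subsection{Blocks of an orbit}
Given an orbit $(z_i)$, call $[i,j]$ a \emph{block} if $z_i\in P$ for some $(P,Q,j-i)\in\cR$. This element is unique by (A3). Note that $z_i\in\Gamma^s$ if and only if there are arbitrarily long blocks starting at $i$.

\begin{lemma}\label{l.union}
If $[i,j]$ and $[i',j']$ are blocks and $i\le i'\le j\le j'$, then $[i,j']$ is a block.
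\end{lemma}

\begin{proof}
We use induction on $j'-i'$. If $j'-i'\le1$, then either $j=j'$, or $j=i'$ and (A1) applies.

Otherwise, (A2) splits $[i',j']$ into shorter blocks $[i',e]$ and $[e',j']$, with $e'=e$ or $e'=e+N_0$. Since $z_j\in R$, we have $j\ge e'$ or $j\le e$. In the first case, apply the induction hypothesis to $[i,j]$ and $[e',j']$. In the second case, it shows that $[i,e]$ is a block. The horizontal strip of this block is contained in that of $[i',e]$. By (A1) or (B1), it can be composed with $[e',j']$.
\end{proof}

\begin{corollary}\label{c.union}
Suppose that the itinerary of $z$ contains the block $[i_j,e_j]$. Then no block starts in $[i_j,e_j]$ and ends after $e_j$. In particular, every point of $W^s_{\rm loc}\setminus\cE^+$ has a finite itinerary.
\end{corollary}

\begin{proof}
By Lemma \ref{l.union}, such a block would place $z_{i_j}$ in a strip thinner than $P_j$. If the itinerary is infinite, every $n\ge0$ with $z_n\in R$ lies in some $[i_j,e_j]$, and so $z_n\notin\Gamma^s$.
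\end{proof}

\subsection{A consequence of regularity}
The next lemma says that an element cannot come very close to a tangency at both of its ends. The same mechanism underlies \cite[Lemma 24]{PY09}.

\begin{lemma}\label{l.reg}
Let $(P,Q,n)\in\cR$ and $\sigma=c\max\{|P|,|Q|\}^{1/\beta_1}$, with $c$ a small constant. At least one of the following holds.
\begin{itemize}
\item[(L)] Every $z\in\Lambda\cap L_u$ with $G(z)\in P$ lies in a strip $Q'$ such that $Q'\tr P$ and $\delta(Q',P)\ge\sigma$.
\item[(R)] For every $z\in\Lambda\cap L_u\cap Q$, the point $G(z)$ lies in a strip $P'$ such that $Q\tr P'$ and $\delta(Q,P')\ge\sigma$.
\end{itemize}
If $c(P)$ meets $\Lambda$, then \textup{(L)} holds.
\end{lemma}

\begin{proof}
By symmetry, assume $|P|\ge|Q|$. Let $C_1\ge1$ be such that $|P'|\le C_1|P''|$ whenever $P'\subset P''$. Let $I=I_m$ be the largest interval with $C_1|I|^\beta<|P|$.

We claim that some $I$-transverse strip of $\cR(I)$ contains $P$ or $Q$. If $(P,Q,n)\in\cR(I)$, this is (B5). Otherwise, repeated use of (B6) gives $(P^*,Q^*,n^*)\in\cR(I)$ such that $P\subset P^*$ and $Q^*$ is $I$-critical. Since $|P^*|>|I|^\beta$, the strip $P^*$ is $I$-transverse by (B5). This proves the claim.

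Suppose that the transverse strip contains $P$. By (B4), (B1), (B3) and \eqref{e.delta}, statement (L) holds with $\sigma$ replaced by $|I|/C$. If $m\ge1$, the choice of $I$ gives $|I|\gtrsim|P|^{(1+\tau)/\beta}\ge|P|^{1/\beta_1}$, and (L) follows. If $m=0$, the relation $\tr_I$ never holds, so by (B4) there is no point $z$ to consider. If the transverse strip contains $Q$, we get (R) in the same way.

Finally, let $z\in\Lambda\cap c(P)$. Applied to $F(z)$, statement (R) would put $z$ in the domain of an allowed parabolic composition, which is a strip thinner than $P$. So (R) fails.
\end{proof}

\subsection{Counting children}
For $Q\subset Q_u$, let $\cT(Q)$ be the set of strips which are maximal among those $P$ with $Q\tr P$. These strips are pairwise disjoint. By (A3), each non-simple child of the domain of $F=(P,Q,n)$ comes from a parabolic composition of $F$ with an element whose domain $P_1$ belongs to $\cT(Q)$. We call $\delta(Q,P_1)$ the \emph{depth} of this child.

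In \cite[\S8.1]{PY09} children are counted according to their width. We need to count them according to their depth.

\begin{lemma}\label{l.count}
For $Q\subset Q_u$ and $0<\xi<1$, there are at most $\xi^{-C\eta}$ strips $P\in\cT(Q)$ with $\delta(Q,P)\ge\xi$.
\end{lemma}

\begin{proof}
Let $\nu(\xi)\in[0,\infty]$ be the supremum of this number over $Q$. It vanishes for $\xi>C\eps_0$. Consider $P\in\cT(Q)$ with $\delta(Q,P)\ge\xi$ and $P\neq P_s$. Let $\widetilde P\subset P_s$ be its parent, and let $\widetilde Q$ be the image of $\widetilde P$.

\emph{Step 1: location of the parent.} Choose a strip $Q''\subset Q$ with $|Q''|\le|\widetilde P|$. If $\delta(Q,\widetilde P)\ge C|\widetilde P|^{1-\eta}$ with $C$ large, then $Q''\tr\widetilde P$ by \eqref{e.delta} and (B3). By (B2) we would get $Q\tr\widetilde P$, against the maximality of $P$. So $\delta(Q,\widetilde P)\lesssim|\widetilde P|^{1-\eta}$. Combining this with \eqref{e.delta} and (B3), we find
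\begin{equation}\label{e.parent}
\xi\le\delta(Q,P)\lesssim|\widetilde P|^{1-\eta},\qquad|Q|\lesssim|\widetilde P|,\qquad|\delta(Q,\widetilde P)|\lesssim|\widetilde P|^{1-\eta}.
\end{equation}
For disjoint strips of width at least $\sigma$, the values of $\delta(Q,\cdot)$ differ by $\gtrsim\sigma$. By Lemma \ref{l.basic}(b), nested chains of strips with widths in $[\sigma,2\sigma)$ have bounded length. Hence there are $\lesssim\sigma^{-\eta}$ possible parents with width in $[\sigma,2\sigma)$.

\emph{Step 2: the children of the parent.} We apply Lemma \ref{l.reg} to the element with domain $\widetilde P$. By Lemma \ref{l.basic}(c), there is a point $z\in\Lambda\cap L_u\cap Q$ with $G(z)\in P$.

Suppose that (L) holds, and let $Q'\ni z$ be the strip it provides. Since $Q\tr\widetilde P$ fails, $Q'\subset Q$. By \eqref{e.delta} and \eqref{e.parent},
\[
|\widetilde P|^{1/\beta_1}\lesssim\delta(Q',\widetilde P)\lesssim|\widetilde P|^{1-\eta}.
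\]
This is impossible, because $|\widetilde P|\lesssim\eps_0$ and $1/\beta_1<1-\eta$. Thus (R) holds.

Let $P_2\in\cT(\widetilde Q)$. Apply (R) to a point of $\Lambda\cap L_u\cap\widetilde Q$ whose image under $G$ is in $P_2$. The resulting strip $P'$ is contained in $P_2$, by maximality. By \eqref{e.delta2}, $\delta(\widetilde Q,P_2)\gtrsim|\widetilde P|^{1/\beta_1}$. It follows that $\widetilde P$ has at most $C+2\nu(c|\widetilde P|^{1/\beta_1})$ children.

\emph{Step 3: the recursion.} Put $\beta_2=(1+\beta_1)/2$, so that $1<\beta_2<\beta_1(1-\eta)$. Sum the bounds of Steps 1 and 2 over dyadic $\sigma$ between $c\,\xi^{1/(1-\eta)}$ and $C\eps_0$. The smallness of $\eps_0$ absorbs the constants, and we get
\[
1+\nu(\xi)\le\xi^{-2\eta}\big(1+\nu(\xi^{1/\beta_2})\big)\qquad\text{for }\xi\le C\eps_0 .
\]
Iterating until the argument exceeds $C\eps_0$ gives $\nu(\xi)\le\xi^{-2\eta\beta_2/(\beta_2-1)}$.
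\end{proof}

The children not counted by this lemma will be grouped together by means of the following remark.

\begin{lemma}\label{l.tip}
Let $\psi$ be a flat horizontal graph and let $\sigma>0$. Let $\mathcal F$ be a totally ordered family of flat vertical graphs such that $\delta(\psi,\varphi)\le\sigma$ for all $\varphi\in\mathcal F$. Then the set
\[
\{w:\ f_{\psi,\varphi}(w)\le\sigma\text{ for some }\varphi\in\mathcal F\}
\]
has diameter at most $4\sigma^{1/2}$.
\end{lemma}

\begin{proof}
Take two points $w_1,w_2$ of this set, with corresponding functions $f_1,f_2$. By monotonicity we may assume $f_1\le f_2$, so that $f_1(w_1)\le\sigma$ and $f_1(w_2)\le\sigma$. If $w^*$ minimizes $f_1$, then $f_1(w)\ge-\sigma+\frac12(w-w^*)^2$. Both points are therefore within $2\sigma^{1/2}$ of $w^*$.
\end{proof}

\subsection{Box dimension of the laminations}
For a vertical strip $P$, define
\[
S_d(P)=\sum_{P'\subset P}\big(|P'|/|P|\big)^d,
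\]
where the sum runs over all strips contained in $P$. Part (a) below is close to the estimates of \cite[\S8.2]{PY09}.

\begin{lemma}\label{l.series}
\begin{itemize}
\item[(a)] Let $\kappa>0$. If $\eta,\eps_0$ are small, then $S_{d_s^0+\kappa}(P)\lesssim1$ for all $P$.
\item[(b)] If $d>d_s$, then $S_d(R_a)<\infty$ for every rectangle $R_a$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Let $d=d_s^0+\kappa$. By Bowen's formula and the continuity of the dimension of the horseshoe \cite[Chapter 4]{PT}, the sum of $|P'|^d$ over pure elements is bounded, uniformly for small $t$. So the descendants of a strip reached through simple children only contribute at most a constant $C_1$.

A non-simple child of depth $\delta$ has relative width $\lesssim\delta^{1/2}$. By Lemma \ref{l.count}, all the non-simple children of a strip contribute at most $C\eps_0^{d/2-C\eta}$, which is less than $1/(2C_1)$. Sorting descendants by their number $l$ of non-simple steps, we get $S_d(P)\le C_1\sum_{l\ge0}2^{-l}$.

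(b) Suppose that the series diverges, and pick $d'\in(d_s,d)$. For arbitrarily small $\rho$, there are at least $\rho^{-d'}$ strips in $R_a$ with width in $[\rho,2\rho)$. By Lemma \ref{l.basic}(b), a fixed proportion of them are pairwise disjoint and are mapped into the same rectangle. Composing with a fixed pure element, we obtain $N\ge c\rho^{-d'}$ elements from $R_a$ to $R_a$, with disjoint domains of width $\gtrsim\rho$.

Their simple compositions of length $l$ have $N^l$ disjoint domains, each of width at least $(c\rho)^l$. These domains shrink to a Cantor set of stable curves. By the mass distribution principle, its transverse dimension is at least $\log N/\log(1/(c\rho))$. For small $\rho$ this exceeds $d_s$, a contradiction.
\end{proof}

\begin{proposition}\label{p.cover}
Let $P$ be a strip, $0<\rho<1$ and $d\ge d_s^0/2$. Let $\cS$ be the set of strips $P'\subset P$ with $|P'|>\rho|P|$. Then $\#\cS\le S_d(P)\rho^{-d}$. Moreover, there is a family of $\lesssim S_d(P)\rho^{-d}$ bands $P''[J]$, with $P''\subset P$ and of width $\lesssim\rho|P|$, such that:
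\begin{itemize}
\item each stable curve in $P$ is contained in one of these bands;
\item each point of $P\cap W^s_{\rm loc}$ lies in one of these bands, or in $c(P')$ for some $P'\in\cS$.
\end{itemize}
\end{proposition}

\begin{proof}
The bound on $\#\cS$ is clear. For the rest, consider the thinnest member of $\cS$ containing a given point or curve. We see that it suffices to put each child of each $P'\in\cS$ inside a band, unless that child is itself in $\cS$.

Fix $P'\in\cS$, with image $Q'$, and put $\zeta=\rho|P|/|P'|<1$. By Lemma \ref{l.count}, the number of children which are simple or have depth at least $\zeta^2$ is $\lesssim\zeta^{-C\eta}\le\zeta^{-d}$. Those not in $\cS$ are themselves bands of width $\lesssim\rho|P|$.

The remaining children come from strips $P_1\in\cT(Q')$ with $\delta(Q',P_1)<\zeta^2$. For these, $|Q'|+|P_1|\lesssim\zeta^2$ by (B3). Take a leaf $\psi$ of $Q'$ and one leaf of each such $P_1$, and apply Lemma \ref{l.tip} with $\sigma=C\zeta^2$. It shows that the coordinate $w$ varies by $\lesssim\zeta$ on the union of the sets $Q'\cap G^{-1}(P_1)$. The same then holds for the coordinate $x$. So all these children lie in a single band $P'[J]$ with $|J|\lesssim\zeta$.

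The total number of bands is $\lesssim\sum_{P'\in\cS}\zeta^{-d}\le S_d(P)\rho^{-d}$.
\end{proof}

Taking $P=R_a$ and using Lemma \ref{l.series}(b), we obtain:

\begin{corollary}\label{c.box}
The set of stable curves in a rectangle, with the uniform distance between graphs, has upper box dimension at most $d_s$. For unstable curves the bound is $d_u$.
\end{corollary}

\section{The dimension of the horseshoe}\label{s.horseshoe}

We split $\Lambda\cap R$ into $\Lambda\cap\cE^+$, $\Lambda\cap\cE^-$ and the remaining set $\Lambda^{\rm reg}$. The iterates of these three sets cover $\Lambda$. Theorem \ref{t.B} is a consequence of the two propositions below.

\begin{proposition}\label{p.reg}
$\HD(\Lambda^{\rm reg})=d_s+d_u$.
\end{proposition}

\begin{proposition}\label{p.exc}
Let $\kappa>0$. If $\tau,\eta,\eps_0$ are small enough, then
\[
\HD(\Lambda\cap\cE^+)\le\max\{1,\ d_u^0+2(d^0-1)\}+\kappa .
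\]
\end{proposition}

Indeed, by \eqref{e.PY} and \eqref{e.room}, the maximum in Proposition \ref{p.exc} is smaller than $d^0$. Since $d_s+d_u$ is close to $d^0$, we get $\HD(\Lambda\cap\cE^+)<d_s+d_u$. The same holds for $\cE^-$ by time reversal.

\subsection{Proof of Proposition \ref{p.reg}}
\emph{Lower bound.} The set $\Gamma^s\cap\Gamma^u$ is contained in $\Lambda^{\rm reg}$. In a rectangle $R_a$, every stable curve meets every unstable curve, by \eqref{e.cone}. Let $K^s$ and $K^u$ be the intersections of $\Gamma^s$ and $\Gamma^u$ with a horizontal and a vertical segment crossing $R_a$. The two holonomies define a Lipschitz map from $\Gamma^s\cap\Gamma^u\cap R_a$ onto $K^s\times K^u$. By Marstrand's product inequality \cite{Ma},
\[
\HD(\Lambda^{\rm reg})\ge\HD(K^s\times K^u)\ge\HD(K^s)+\HD(K^u)=d_s+d_u .
\]

\emph{Reduction to a single fold.} We claim that every point of $\Lambda^{\rm reg}$ has an iterate in $\Gamma^s\cap\Gamma^u$ or in
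\[
Z=\Gamma^u\cap L_u\cap G^{-1}(\Gamma^s).
\]
(Compare with the description of the intersection of $\Lambda$ with an unstable curve in \cite[Section 11]{PY09}.)

After replacing the point by a backward iterate, we have $z\in\Lambda\cap\Gamma^u$ and $z\notin\cE^+$. By Corollary \ref{c.union}, the itinerary of $z$ stops at some $z_{i_k}\in\Gamma^s$. If $k=0$ we are done. Otherwise we show by induction that $z_{e_j}\in\Gamma^u$ for all $j<k$, which gives $z_{e_{k-1}}\in Z$.

For $j=0$ this follows from (A1). Let $1\le j<k$. As $c(P_j)$ meets $\Lambda$, alternative (L) of Lemma \ref{l.reg} holds for $F_j$. It provides a block $[i,e_j]$ with $i\le e_{j-1}$. By the induction hypothesis, arbitrarily long blocks end at $e_{j-1}$. By Lemma \ref{l.union}, arbitrarily long blocks end at $e_j$. The claim is proved.

\emph{Upper bound.} Fix $\eps>0$. By Corollary \ref{c.box}, for small $\rho$ we can choose $\rho$-dense families of at most $\rho^{-d_s-\eps}$ stable curves and at most $\rho^{-d_u-\eps}$ unstable curves. We can do the same for the curves contained in $P_s$ and in $Q_u$.

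By \eqref{e.cone}, the $\rho$-neighbourhoods of a stable and an unstable curve meet in a set of diameter $\lesssim\rho$. Hence $\HD(\Gamma^s\cap\Gamma^u)\le d_s+d_u$.

A point of $Z$ is given by an unstable curve $\psi$, a stable curve $\varphi$, and a zero $w$ of $f=f_{\psi,\varphi}$. For $m\ge1$, let $Z_m$ be the set where $|f'(w)|\ge1/m$. Let $Z_0$ be the set where $f'(w)=0$. Choose $\psi_*,\varphi_*$ in the dense families, $\rho$-close to $\psi,\varphi$, and put $f_*=f_{\psi_*,\varphi_*}$. Then $|f-f_*|\lesssim\rho$. Since second derivatives are bounded, $|f'-f_*'|\lesssim\rho^{1/2}$.

For a point of $Z_m$ and small $\rho$, we thus have $|f_*(w)|\lesssim\rho$ and $|f_*'(w)|\ge1/(2m)$. As $f_*$ is convex, $w$ is confined to two intervals of length $\lesssim m\rho$. So each pair $(\psi_*,\varphi_*)$ accounts for two sets of diameter $\lesssim m\rho$. This gives $\HD(Z_m)\le d_s+d_u$.

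For a point of $Z_0$ we have $\min f=f(w)=0$. Therefore $\delta(\psi_*,\varphi)\lesssim\rho$ and $f_{\psi_*,\varphi}(w)\lesssim\rho$. The stable curves in $P_s$ are totally ordered. By Lemma \ref{l.tip}, for a given $\psi_*$ all such $w$ lie in an interval of length $\lesssim\rho^{1/2}$. So $Z_0$ is covered by $\lesssim\rho^{-d_u-\eps-1/2}$ sets of diameter $\rho$. Together with the symmetric bound, this gives
\[
\HD(Z_0)\le\tfrac12+\min\{d_s,d_u\}\le d_s+d_u ,
\]
because $d_s+d_u>1$. \qed

\subsection{Intermediate points of an affine-like iterate}
For exceptional points we need one more estimate.

\begin{lemma}\label{l.lip}
Let $F=(P,Q,n)\in\cR$, and let $0\le i\le n$ be such that $g^i(P)\subset R$. Then the map $\Phi_{F,i}(y,x)=g^i(A(y,x),y)$ is Lipschitz, with a constant independent of $F$ and $i$.
\end{lemma}

\begin{proof}
We use the maximum norm. If $F$ is pure, it is a simple composition of pure elements of lengths $i$ and $n-i$. Then $\Phi_{F,i}$ is the map $(X,Y)$ from the proof of Lemma \ref{l.comp}, and its derivative is bounded by \eqref{e.cone}.

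Otherwise $F$ is a parabolic composition of shorter elements $F_0,F_1$, and either $i\le n_0$ or $i\ge n_0+N_0$. The two cases are symmetric. In the first,
\[
\Phi_{F,i}(y,x)=\Phi_{F_0,i}\big(y,\,x_u(W(y,x),y)\big).
\]
By \eqref{e.W} and (B3), the first derivatives of $x_u(W(y,x),y)$ are
\[
\lesssim(|Q_0|+|P_1|)\delta^{-1/2}\lesssim\eps_0^{1/2}.
\]
So the inner map is $1$-Lipschitz, and the Lipschitz constant does not grow. We conclude by induction on $n$.
\end{proof}

\subsection{Proof of Proposition \ref{p.exc}}
Let $d=\max\{1,d_u^0+2(d^0-1)\}+\kappa$. It suffices to prove $\HD(\Lambda\cap\cE^+(P_0))\le d$ for fixed $P_0$.

Take $k\ge1$ and an admissible sequence $(P_0,\dots,P_k)$. This sequence determines the time $e_k$. Put $\rho=|Q_k|^{(1-\eta)/2}$. By (C1), there is an interval $J_k$ of length $\lesssim\rho$ which contains the $x$-coordinate of $z_{e_k}$ for all $z\in\Lambda\cap\cE^+(P_0,\dots,P_k)$.

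\emph{Step 1: a block around time $0$.} Let $z$ be such a point. Alternative (L) of Lemma \ref{l.reg} holds for $F_k$. Hence $z_{e_{k-1}}$ lies in a strip $Q^\circ$ with $Q^\circ\tr P_k$ and $\delta(Q^\circ,P_k)\gtrsim|Q_k|$. By \eqref{e.delta2}, we may take $Q^\circ$ maximal among the strips transverse to $P_k$. By the symmetric form of Lemma \ref{l.count}, there are $\lesssim|Q_k|^{-C\eta}$ possibilities for $Q^\circ$.

Composing the element of $Q^\circ$ with $F_k$, we get an element $E=(P_E,Q_E,n_E)$ with $z_{e_k}\in Q_E\subset Q_k$. There are $\lesssim|Q_k|^{-C\eta}$ possibilities for $E$. The block $[i,e_k]$ of $E$ starts at a time $i\le e_{k-1}$. By Corollary \ref{c.union}, $i$ lies in none of the intervals $[i_j,e_j]$ with $j<k$. Since $z_i\in R$, this forces $i<0$. Thus time $0$ is an intermediate time of $E$, and $g^{-e_k}(Q_E)\subset R$ by connectedness.

\emph{Step 2: bands give small sets.} Let $Q''[J]$ be a horizontal band of width $\lesssim\rho|Q_E|$, with $Q''\subset Q_E$. We claim that
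\begin{equation}\label{e.small}
\diam g^{-e_k}\big(Q''[J]\cap\{x\in J_k\}\big)\lesssim\rho .
\end{equation}
Let $F''$ be the element with image $Q''$, and let $(A'',B'')$ be its implicit representation. The points in question are $(x,B''(y,x))$, with $y\in J$ and $x\in J_k$.

First vary $x$ in $J_k$, keeping $y$ fixed. By Lemma \ref{l.lip} for $F''$, the image under $g^{-e_k}$ moves by $\lesssim\rho$. Next vary $y$ in $J$, keeping $x$ fixed. The point moves vertically inside $Q_E$ by $\lesssim\rho|Q_E|$. By \eqref{e.cone}, its variable $y$ in the implicit representation of $E$ changes by $\lesssim\rho$. By Lemma \ref{l.lip} for $E$, the image under $g^{-e_k}$ again moves by $\lesssim\rho$. This proves \eqref{e.small}.

\emph{Step 3: the number of bands.} The points $z_{e_k}$ belong to $Q_E\cap W^u_{\rm loc}$. Apply the horizontal forms of Lemma \ref{l.series}(a) and Proposition \ref{p.cover} to $Q_E$, with exponent $d_u^0+\kappa/2$. They cover $Q_E\cap W^u_{\rm loc}$ by $\lesssim\rho^{-d_u^0-\kappa/2}$ bands of width $\lesssim\rho|Q_E|$, together with $\lesssim\rho^{-d_u^0-\kappa/2}$ cores $c(Q')$, where $Q'\subset Q_E$.

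If such a core is non-empty, its element $(P',Q',n')$ is in $\cC_+$. By (C1), the core lies in a band $Q'[J']$ with $|J'|\lesssim|P'|^{(1-\eta)/2}$. Cut $J'$ into $\lesssim1+\rho^{-1}|P'|^{(1-\eta)/2}$ intervals of length at most $\rho$. Each of them gives a band of width $\lesssim\rho|Q_E|$.

Now use \eqref{e.small} and let $E$ vary. We find that $\Lambda\cap\cE^+(P_0,\dots,P_k)$ is covered by at most
\[
C|Q_k|^{-C\eta}\Big(\rho^{-d_u^0-\kappa/2}+\rho^{-1}\sum_{\cC_+,\ Q'\subset Q_k}|P'|^{(1-\eta)/2}\Big)
\]
sets of diameter $\lesssim\rho$.

\emph{Step 4: summation.} We have $d-d_u^0-\kappa/2\ge2(d^0-1)+\kappa/2$ and $d-1\ge\kappa$. Put $\sigma_k=\eps_0^{\beta_1^k}$, so that $|Q_k|\le\sigma_k$. Summing over the admissible sequences with (C3), we get, for small $\eta$, a cover of $\Lambda\cap\cE^+(P_0)$ such that
\[
\sum\diam^d\lesssim\sum_{\substack{\cC_-\\|Q|\le\sigma_k}}|Q|^{d^0-1+\kappa/8}
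+\sum_{\cC_+}|P'|^{(1-\eta)/2}\sum_{\substack{Q\supset Q'\\|Q|\le\sigma_k}}|Q|^{\kappa/4}.
\]
The first term tends to $0$ as $k\to\infty$, by (C4). In the second term, the strips $Q\supset Q'$ are nested, so the inner sum is $\lesssim\sigma_k^{\kappa/4}$ by Lemma \ref{l.basic}(b). The series $\sum_{\cC_+}|P'|^{(1-\eta)/2}$ converges by the symmetric form of (C4), since \eqref{e.room} gives $d^0-1<1/2$. So the second term tends to $0$ as well.

This proves Proposition \ref{p.exc}, and completes the proof of Theorem \ref{t.B}. \qed

\end{document}
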